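# On the polynomial hull of a 2-sphere

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathbb B$ be the open unit ball in $\mathbb C^2_{z,w}$, let $S$ be a 2-sphere embedded into $\partial\mathbb B$, and let $\widehat S$ be its polynomial hull. If $S$ is of class $C^1$, we write $\mathcal E$ for the set of its *complex points*, where the tangent plane is a complex line.

Bishop [Bi] found families of holomorphic discs attached to a surface near its elliptic complex points. After the work of Bedford and Gaveau [BG], it was proved by Bedford and Klingenberg [BK] and by Kružilin [K] that $\widehat S$ is a 3-ball foliated by such discs if $S$ is smooth and all its complex points are elliptic or hyperbolic. Shcherbina [S1] decomposed the hull into discs with no smoothness at all, for continuous graphs over the boundary of a strictly convex domain in $\mathbb C\times\mathbb R$. In [S2] he showed that just below the class $C^2$ the set $\mathcal E$ can contain a Jordan curve of positive area, so that complex points can no longer be treated one at a time.

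These results lead to the question whether every 2-sphere in $\partial\mathbb B$ is filled by holomorphic discs. We show that the answer is yes for all $C^1$ spheres and no for most topological spheres.

Let $\Delta$ be the unit disc. An *analytic disc* is the image of a nonconstant holomorphic map of $\Delta$. It is *proper* if this map is a proper map into $\mathbb B$. Let $\mathcal H$ be the group of homeomorphisms of $\partial\mathbb B$, with the complete metric $\max|h-h'|+\max|h^{-1}-h'^{-1}|$. Diffeomorphisms are dense in $\mathcal H$ by the theorems of Moise and Munkres. A sphere is *tame* if it has the form $h(S_0)$, where $h\in\mathcal H$ and $S_0=\partial\mathbb B\cap\{\operatorname{Im}z=0\}$. Tame arcs are the images of a smooth arc in the same way. Uniform convergence of spheres refers to their parametrizations.

**Theorem.** *For 2-spheres $S\subset\partial\mathbb B$ the following holds.*

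1) *If $S$ is of class $C^1$, then $\widehat S\setminus S$ is a disjoint union of proper analytic discs of finite area. The set $\widehat S$ has no interior points, and $\widehat S_n\to\widehat S$ in the Hausdorff metric whenever tame spheres $S_n$ converge uniformly to $S$.*

2) *There is a bi-Lipschitz sphere $S$, smooth outside one point, such that $\widehat S$ has interior points.*

3) *For all $h$ in a residual subset of $\mathcal H$, the tame sphere $S=h(S_0)$ has the following property. The set $\widehat S\setminus S$ is nonempty, but the union of all analytic discs contained in it is of first category in it. In particular, no nonempty relatively open part of $\widehat S\setminus S$ is a union of analytic discs.*

4) *There is a tame arc in $\partial\mathbb B$ that is not polynomially convex. More precisely, every analytic curve defined near $\overline{\mathbb B}$ can be approximated in $\mathbb B$ by analytic curves, each having its boundary in a tame arc.*

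Part 1 makes no assumption on $\mathcal E$ and covers the spheres of [S2]. Part 3 shows that the theorem on continuous graphs does not extend to topological spheres, even to those uniformly close to $S_0$.

Hulls without analytic structure go back to Stolzenberg [St] and Wermer [W], and our use of branch points follows Wermer. Izzo and Stout [IS] obtained such hulls for surfaces in $\mathbb C^3$. Jöricke [J]  constructed wild Cantor sets in $\partial\mathbb B$ with large hulls. Rectifiable arcs are polynomially convex (see [Sto]). The example in part 2 uses the fact that a real pencil of curves has a large hull near a base point; compare [SS].

The main tool for parts 3 and 4 is Lemma 3. It realizes the finger moves of 3-dimensional topology on boundaries of analytic curves, up to a uniformly small isotopy.

## 2. Proof of the first part of the theorem

We first pass a disc through every point of $\widehat S\setminus S$, as a limit of discs attached to nearby smooth spheres. We then move the boundary of such a disc to either side of $S$ by a holomorphic family of matrices that are unitary on the boundary. This forces all the limits to agree.

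**1. Generic spheres.** A $C^\infty$ sphere $\Sigma\subset\partial\mathbb B$ is *generic* if all its complex points are elliptic or hyperbolic. Such spheres are dense in the $C^1$ topology. We use the following result of [BK] and [K]; see also [DG].

> *If $\Sigma$ is generic, then $\widehat\Sigma$ is a topological 3-ball with boundary $\Sigma$, and $\widehat\Sigma\setminus\Sigma$ is a smooth hypersurface in $\mathbb B$ foliated by properly embedded holomorphic discs. All but finitely many of them are smoothly embedded up to the boundary and transversal to $\partial\mathbb B$.*

We call the latter discs *regular leaves*. We denote the two components of $\partial\mathbb B\setminus\Sigma$ by $U^\pm(\Sigma)$, and use the same notation for any tame sphere. The set $\overline{\mathbb B}\setminus\widehat\Sigma$ has two components $G^\pm(\Sigma)\supset U^\pm(\Sigma)$.

We often use the upper semicontinuity of hulls: a compact set that misses $\widehat K$ also misses the hull of a small neighbourhood of $K$.

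**Lemma 1.** *Let $\Sigma$ be generic.*

(a) *The hull of $\overline{U^\mp(\Sigma)}$ does not meet $G^\pm(\Sigma)$.*

(b) *Let $R$ be a compact connected bordered Riemann surface, and let $F:R\to\overline{\mathbb B}$ be continuous, nonconstant and holomorphic inside. If $F(\partial R)$ misses $\widehat\Sigma$, then so does $F(R)$.*

(c) *Let $S$ be tame, and let $q^\pm$ be joined to $U^\pm(S)$ by paths in $\overline{\mathbb B}\setminus\widehat S$. If a tame sphere $S'$ is uniformly close enough to $S$, then $\widehat{S'}$ meets the segment $[q^+,q^-]$. If $S'$ is also generic, then $q^\pm\in G^\pm(S')$.*

**Proof.** (a) Let $Y$ be the hull of $\overline{U^-}$. Then $Y\cap\partial\mathbb B=\overline{U^-}$, and the boundary of $Y\cap G^+$ in $Y$ lies in $\widehat\Sigma$. By Rossi's local maximum principle [Sto], $Y\cap G^+$ lies in the hull of $\widehat\Sigma$, which is $\widehat\Sigma$. Hence it is empty. The other case is symmetric.

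(b) The image of $F$ is not contained in the closure of a leaf. So if it meets one leaf, it meets the neighbouring ones too, including a regular leaf $D$. Let $U\subset\Sigma$ be a disc bounded by $\partial D$. The cycle $D-U$ bounds in $\widehat\Sigma$, so its intersection number with $F$ is zero. But $F(R)$ misses $U$, and all its intersections with $D$ are positive. This is a contradiction.

(c) By semicontinuity the two paths miss $\widehat{S'}$, and they end in $U^\pm(S')$. This proves the claim for generic $S'$. For the remaining $S'$, approximate by generic spheres and use semicontinuity again. $\square$

**2. Limit discs.** Let $S$ be of class $C^1$. Suppose that generic spheres $\Sigma_n$ converge to $S$ in $C^1$. Let $f_n:\Delta\to\mathbb B$ parametrize regular leaves of $\widehat\Sigma_n$, with $f_n(0)\to q\in\mathbb B$. By Stokes' theorem, the area of $f_n(\Delta)$ does not exceed that of $\Sigma_n$. So the Dirichlet integrals are bounded, and a subsequence converges to a map $f$, both locally uniformly and in the Hardy space $H^2$.

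The boundary values $f^*$ lie in $S$ almost everywhere, so $f$ is nonconstant. Since $f$ has finite Dirichlet integral, it belongs to VMOA. That is, the Poisson mean of $|f^*-f(\zeta)|^2$ at $\zeta$ tends to zero as $|\zeta|\to1$. Consequently
$$\operatorname{dist}(f(\zeta),S)\to0\qquad\text{as }|\zeta|\to1. \tag{1}$$
Thus $f(\Delta)$ is a proper analytic disc of finite area in $\widehat S$, and it is an irreducible analytic subset of $\mathbb B$. We call it a *limit disc* of the sequence $\Sigma_n$.

**3. Every point of $\widehat S\setminus S$ lies on a limit disc.** Split $\mathcal E$ into two compact sets $\mathcal E^\pm$, according as the vector $ip$ points into $U^+(S)$ or $U^-(S)$ at $p\in\mathcal E$. Every vector tangent to $\partial\mathbb B$ at $p$ equals $Mp$ for some skew-Hermitian matrix $M$. A partition of unity therefore gives a smooth map $A:\partial\mathbb B\to\mathfrak u(2)$ with two properties:

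- $A=\pm iI$ near $\mathcal E^\pm$;
- the vector field $A(p)p$ is transversal to $S$ and points into $U^+(S)$.

Let $\varphi_\tau$ be the flow of this field. Choose generic $\Sigma_n\to S$ in $C^1$, and $\tau_n\downarrow0$, such that
$$\Sigma_n^\pm:=\varphi_{\pm\tau_n}(\Sigma_n)\subset U^\pm(S).$$
For large $n$ and $|\tau|\le\tau_n$, all complex points of $\varphi_\tau(\Sigma_n)$ lie near $\mathcal E$, where $\varphi_\tau$ is unitary. Hence *all* these spheres are generic.

Let $q\in\widehat S\setminus S$. By Lemma 1(a), $q$ lies neither in $G^+(\Sigma_n^+)$ nor in $G^-(\Sigma_n^-)$. By Lemma 1(c), the two sets
$$\{\tau\in[-\tau_n,\tau_n]:\ q\in G^\pm(\varphi_\tau(\Sigma_n))\}$$
are open. They are disjoint and neither is the whole interval, so they do not cover it. Thus $q$ lies in the hull of some $\varphi_\tau(\Sigma_n)$. Regular leaves are dense in this hull, and step 2 gives a limit disc through $q$.

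**4. Boundary behaviour.** Extend $A$ continuously to $\overline{\mathbb B}$.

**Lemma 2.** *If $f$ is as in step 2, then $A\circ f$ extends continuously to $\overline\Delta$.*

**Proof.** The cluster set $K$ of $f$ at a point $\zeta_0\in\partial\Delta$ is a continuum in $S$. It suffices to show that $A$ is constant on $K$. This is clear if $K\subset\mathcal E$ or if $K$ is a point. Otherwise $K\setminus\mathcal E$ is infinite, and we derive a contradiction.

By the length–area inequality, there are cross-cuts $c_k=\Delta\cap\{|\zeta-\zeta_0|=r_k\}$, with $r_k\to0$, whose images shrink to one point. Choose $p\in K\setminus\mathcal E$ different from that point. By [HW], near $p$ the totally real $C^1$ surface $S$ is the zero set of a nonnegative strictly plurisubharmonic $C^2$ function $\phi$. Fix small $r,\kappa>0$ such that $\phi-\kappa|\cdot|^2$ is plurisubharmonic on the ball $B(p,3r)$, and such that this ball misses $f(c_k)$ for large $k$.

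Put $\Delta_k=\Delta\cap\{|\zeta-\zeta_0|<r_k\}$. By (1), for large $k$ we have $\phi\circ f<\kappa r^2$ on $\Delta_k\cap f^{-1}(B(p,2r))$. Take $\zeta_1\in\Delta_k$ with $q=f(\zeta_1)\in B(p,r)$. The function $\phi\circ f-\kappa|f-q|^2$ is subharmonic on $\{\zeta\in\Delta_k:|f(\zeta)-q|<r\}$. Its upper limit is at most zero at every boundary point of this set, yet it is positive at $\zeta_1$. This is impossible. $\square$

**5. Uniqueness.** Let $\Sigma'_k\to S$ in $C^1$ be generic spheres *disjoint from $S$*, whose hulls converge in the Hausdorff metric to a set $Y$. Let $V=f(\Delta)$ be a limit disc of any sequence $\Sigma_n$.

We first observe that
$$\text{a limit disc }V'\text{ of }\Sigma'_k\text{ that meets }V\text{ coincides with }V. \tag{2}$$
Otherwise the intersection would be isolated, so the approximating leaves would meet for all large $k$ and $n$. But for fixed $k$ and large $n$ the spheres $\Sigma'_k$ and $\Sigma_n$ are disjoint, and then so are the leaves, by Lemma 1(b). Every point of $Y\cap\mathbb B$ lies on such a disc $V'\subset Y$. Hence either $V\subset Y$ or $V\cap Y=\emptyset$.

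Suppose that $V\cap Y=\emptyset$. By transversality there is $\delta>0$ such that, for all small $\varepsilon>0$,
$$e^{\pm\varepsilon M}p\in U^\pm(S)\qquad\text{if }p\in S,\ M\in\mathfrak u(2),\ |M-A(p)|\le\delta. \tag{3}$$
By Lemma 2 and Fejér's theorem, there is a matrix Laurent polynomial $M(\zeta)$ that is skew-Hermitian on $\partial\Delta$ and differs there from $A\circ f$ by less than $\delta$. Define holomorphic maps
$$f^\tau(\zeta)=e^{\tau M(\zeta)}f(\zeta),\qquad \tfrac12\le|\zeta|<1.$$
Fix $\varepsilon$ so small that the compact connected set
$$Z=\{f^\tau(\zeta):\ |\zeta|=\tfrac12,\ |\tau|\le\varepsilon\}$$
lies in $\mathbb B\setminus Y$. By (3), the cluster set of $f^{\pm\varepsilon}$ along $\partial\Delta$ is a compact subset of $U^\pm(S)$. By the maximum principle, $f^{\pm\varepsilon}$ maps into $\mathbb B$.

For large $k$, these cluster sets lie in $U^\pm(\Sigma'_k)$, and $Z$ misses the hull of $\Sigma'_k$. Apply Lemma 1(b) on the annulus $\frac12\le|\zeta|\le r$, with $r$ close to 1. It shows that the image of $f^{\pm\varepsilon}$ lies in $G^\pm(\Sigma'_k)$. The connected set $Z$ then meets both $G^+(\Sigma'_k)$ and $G^-(\Sigma'_k)$, which is absurd.

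So $Y$ contains every limit disc. By step 3 and semicontinuity, $Y=\widehat S$. If two limit discs have a common point, then by (2) both coincide with a limit disc of $\Sigma'_k$ through that point. Hence $\widehat S\setminus S$ is a disjoint union of limit discs.

In particular, the hulls of $\Sigma_n^+$ and of $\Sigma_n^-$ both converge to $\widehat S$. They are disjoint from $\widehat S$ by Lemma 1(b), so $\widehat S$ has no interior points. Moreover, arbitrarily near any point of $\widehat S$ these hulls contain points $q^\pm$ as in Lemma 1(c). Together with semicontinuity, this gives $\widehat S_n\to\widehat S$ for tame spheres $S_n\to S$. The first part is proved. $\square$

## 3. Proof of the second part of the theorem

Let $p=(0,1)$. For $w\in\overline\Delta\setminus[0,1]$ put
$$\alpha(w)=\arg w+\arg(1-w),\qquad 0<\arg w<2\pi,\quad |\arg(1-w)|<\tfrac\pi2 .$$
Let $\chi$ be a smooth function equal to 1 on $[0,\frac14]$ and to 0 on $[\frac12,\infty)$. The part of $\partial\mathbb B\setminus\{p\}$ where $|z|\le\frac12|1-w|$ contains no point with $w\in[0,1]$. Hence
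$$\vartheta(z,w)=\chi\big(|z|/|1-w|\big)\,\alpha(w)$$
is smooth on $\partial\mathbb B\setminus\{p\}$. On its support $|\nabla\vartheta|\le C/|1-w|$, so $|z||\nabla\vartheta|$ is bounded. Therefore
$$\Psi(z,w)=(ze^{i\vartheta(z,w)},w),\qquad\Psi(p)=p,$$
is a bi-Lipschitz homeomorphism of $\partial\mathbb B$, smooth outside $p$. Its inverse is obtained by changing the sign of $\vartheta$. Put $S=\Psi(S_0)$.

For real $t$ with $|t|\le\frac14$, the curve $z=tw(1-w)$ meets $\partial\mathbb B$ inside $S$. Indeed, at an intersection point other than $p$ we have $\vartheta=\alpha$, and $ze^{-i\alpha}$ is real. So $\widehat S$ contains the points of these curves with $|w|\le\frac12$.

Let $P$ be a polynomial with $|P|\le1$ on $S$. Write
$$P(tw(1-w),w)=\sum_k p_k(t)w^k,\qquad\deg p_k\le k.$$
Cauchy's inequality gives $|p_k|\le2^k$ on $[-\frac14,\frac14]$. Bernstein's inequality then gives $|p_k(t)|\le18^k$ for complex $t$ with $|t|\le1$. Thus $|P|\le2$ on the set
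$$\{(tw(1-w),w):\ |t|\le1,\ |w|\le\tfrac1{36}\}.$$
Applying this to the powers of $P$, we see that this set lies in $\widehat S$. It has interior points. $\square$

## 4. Proof of the third part of the theorem

First we show how to remove the boundary of an analytic curve from a surface with a free edge. Repeating this, we confine the boundary to a thin tube. Two such tubes near a sphere can then be separated by a uniformly small deformation of that sphere. We apply this to two sharply bent discs that pass very close to each other. The hull of the deformed sphere must pass between them, where there is no room for a disc of definite size. A category argument finishes the proof.

By a *curve* we now mean a set $V=\{f=0\}\cap\overline{\mathbb B}$, where $f\not\equiv0$ is holomorphic near $\overline{\mathbb B}$. We put $\partial V=V\cap\partial\mathbb B$.

The phrase "there is a curve $V'$ *close to* $V$" has the following meaning. Given a holomorphic defining function of $V$ in $\mathbb B$, the curve $V'$ can be chosen with a defining function in $\mathbb B$ that approximates it as well as we wish on any prescribed compact subset of $\mathbb B$.

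For a diffeomorphism $\chi$ of $\partial\mathbb B$ put $\|\chi\|=\max|\chi(p)-p|$. This quantity is subadditive under composition, and $\|\chi^{-1}\|=\|\chi\|$.

**1. Removing the boundary from a wall.**

**Lemma 3.** *Let $V$ be a curve, and let $T\subset\partial\mathbb B$ be an open set containing $\partial V$. Let $\Pi\subset\partial\mathbb B$ be a finite union of disjoint smoothly embedded closed rectangles. Assume that every component of $\Pi\cap T$ contains a point of $\partial\Pi$. Then there are a curve $V'$ close to $V$ and a diffeomorphism $\chi$ supported in $T$, with $\|\chi\|$ arbitrarily small, such that $\partial V'\subset\chi(T\setminus\Pi)$.*

**Proof.** Subtracting a small generic constant from $f$, we make $V$ transversal to $\partial\mathbb B$. Then $L=\partial V$ is a smooth link, transversal to the complex tangent lines of $\partial\mathbb B$. After moving $\Pi$ slightly, $L$ meets it transversally in finitely many interior points. By induction it is enough to remove one such point $p$ without creating new ones.

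*The path.* Choose an embedded arc $c\subset T$ which meets $L$ only at $p$. It should start in $\Pi$ just before $p$, run in $\Pi$ through $p$ to $\partial\Pi$, cross $\partial\Pi$, and end shortly afterwards.

Every arc in a contact 3-manifold can be made Legendrian, here complex tangential, by a uniformly small isotopy (see [Ge]). Doing this first near $p$, we can take the isotopy to preserve $L$ and to be supported in $T$. Extend the resulting arc to an embedded closed Legendrian curve that meets $L$ only at $p$. A $C^\infty$-small perturbation makes it real analytic, still passing through $p$.

Carrying $\Pi$ along, we may therefore assume that $c$ lies on a real analytic Legendrian curve $\ell:\mathbb R/\mathbb Z\to\partial\mathbb B$, with $\ell(0)=p$. We may also assume that for some $0<x_2<x_1<1$ the arc $\ell([0,x_1])$ lies in $T$ and leaves $\Pi$ at $\ell(x_2)$.

*Coordinates.* Extend $\ell$ holomorphically to $\sigma=x+iy$ with $|y|$ small. The vectors $\ell$ and $\ell'$ are orthogonal for real $\sigma$. Hence
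$$(\sigma,\eta)\mapsto e^{\eta}\ell(\sigma)$$
defines holomorphic coordinates near the curve. In these coordinates
$$\partial\mathbb B=\{\operatorname{Re}\eta=-\beta(\sigma)\},\qquad\beta=\log|\ell(\sigma)|=|\ell'(x)|^2y^2+O(y^3). \tag{4}$$
Here the term linear in $y$ vanishes because $\ell$ is Legendrian, and the quadratic term is found by taking the Laplacian of $|\ell|^2$. In particular, the annulus $C=\{\eta=0\}$ meets $\overline{\mathbb B}$ exactly along $\ell$.

The curves $V$ and $C$ are transversal at $p$. So near $p$ the curve $V$ is a graph $\sigma=\psi(\eta)$ with $\psi(0)=0$. Fix $\lambda>0$ with $\lambda|\psi'(0)|<\frac12$, and consider the strip
$$\Pi_0=\partial\mathbb B\cap\{\operatorname{Im}\eta=-\lambda y\}.$$
It contains $\ell$ and is transversal to $L$ at $p$.

Rotate the normal planes of $\ell$ in a thin tube, so that near $\ell([0,x_1])$ the surface $\Pi$ is contained in $\Pi_0\cap\{x\le x_2\}$. Near $p$ this can be done preserving $L$, since both surfaces are transversal to $L$. Further along there is no obstruction, since the angle of rotation at the far end is arbitrary. This diffeomorphism is uniformly small because the tube is thin. Together with the previous ones it forms $\chi$, and we keep the name $\Pi$ for the moved surface.

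*The new curve.* In a ball $W$ slightly larger than $\overline{\mathbb B}$, the set $C\cap W$ is a closed submanifold. Let $g\in\mathcal O(W)$ be a defining function for it. Then $g$ has no zeros in $\mathbb B$, and $g=\eta g_1$ near $\ell$ with $g_1\ne0$. Put
$$b(\sigma)=\cot\pi\sigma-\cot\pi x_1 .$$
This function is positive on $(0,x_1)$ and negative on $(x_1,1)$. Its only pole is at 0; it is simple, with residue $1/\pi$, and it is cancelled by the zero of $f|_C$. By Cartan's extension theorem there is $k\in\mathcal O(W)$ with $k=-g_1fb$ on $C\cap W$. For small $\delta>0$ let
$$V'=\{fg=\delta k\}\cap\overline{\mathbb B}.$$
In $\mathbb B$ this curve is defined by $f-\delta k/g$, so it is close to $V$. As $\delta\to0$, the set $\partial V'$ accumulates only on $L\cup\ell$. Along any compact part of $L\setminus\{p\}$ it is a $C^1$-small perturbation of $L$.

Near a point of $\ell$ other than $p$, the equation of $V'$ is
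$$\eta=-\delta\,\widetilde b(\sigma,\eta),\qquad\widetilde b(\sigma,0)=b(\sigma). \tag{5}$$
Near $p$ it is
$$\eta\,(\sigma-\psi(\eta))=-\delta\,\kappa(\sigma,\eta),\qquad\kappa(0,0)=1/\pi. \tag{6}$$
The holomorphic functions $\widetilde b$ and $\kappa$ do not depend on $\delta$, and neither do the neighbourhoods in the following three observations.

- Near $\ell(x)$ with $x_1<x<1$, equation (5) gives $\operatorname{Re}\eta>0$. By (4) there are no points of $\partial V'$ there. Hence $\partial V'\subset T$ for small $\delta$.

- On $\Pi_0$ we have $\eta=-i\lambda y(1+O(y))$. So $\eta$ is zero or has argument close to $\pm\pi/2$. Near $\ell(x)$ with $0<x\le x_2$, the right side of (5) is nonzero and has argument close to $\pi$. Thus $\partial V'$ misses $\Pi$ there.

- On $\Pi_0$ near $p$ we have $|\psi(\eta)|\le|y|/2$. So for $y\neq0$ the imaginary part of $\sigma-\psi(\eta)$ has the sign of $y$, and $-iy(\sigma-\psi(\eta))$ has positive real part. The left side of (6) is therefore zero or has argument at most $2\pi/3$ in absolute value. The right side is nonzero and has argument close to $\pi$. Thus $\partial V'$ misses $\Pi$ near $p$.

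So the point $p$ has been removed, and the other intersection points have only moved slightly. $\square$

**2. Thin tubes.** Regard $\mathbb R^3$ as a subset of $\partial\mathbb B$. A *box* is a set $Q=[a,b]\times[-r,r]^2$. The *width* on $Q$ of a diffeomorphism $h$ of $\partial\mathbb B$ is the largest diameter of the sets $h(\{x\}\times[-r,r]^2)$, $a\le x\le b$.

**Lemma 4.** *Let $\partial V\subset h(\operatorname{int}Q)$ and $\varepsilon>0$. Then there are a curve $V'$ close to $V$, a box $Q'=[a',b']\times[-r',r']^2\subset\operatorname{int}Q$, and a diffeomorphism $h'=\chi\circ h\circ\theta$, such that:*

- *$a'-a$, $b-b'$ and $r'$ are less than $\varepsilon$;*
- *$\theta$ is supported in $\operatorname{int}Q$ and changes the first coordinate by less than $\varepsilon$;*
- *$\chi$ is supported in $h(\operatorname{int}Q)$ and $\|\chi\|<\varepsilon$;*
- *$h'$ has width less than $\varepsilon$ on $Q'$, and $\partial V'\subset h'(\operatorname{int}Q')$.*

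**Proof.** Subdivide $[a,b]$ with a small mesh $\mu$. At the division points slit the rectangle $[a,b]\times[-r,r]$ vertically, alternately from the top and from the bottom, leaving gaps of length $\mu$. What remains of the open rectangle is a zigzag corridor of width $\mu$.

Apply Lemma 3 with $T=h(\operatorname{int}Q)$ and $\Pi=h(\text{slits}\times[-r,r])$. The ends of the slits provide the required points of $\partial\Pi$. We obtain a curve whose boundary lies in $\chi_1h(K\times(-r_1,r_1))$, where $K$ is a compact subset of the corridor and $r_1<r$.

Now take a thin rectangle $[a_1,b_1]\times[-r',r']$, with $a_1$ near $a$ and $b_1$ near $b$. First bend it by a vertical isotopy so that it runs along the corridor. Then widen it along short cross-cuts of the corridor until its interior covers $K$. This isotopy is compactly supported in the open rectangle and changes the first coordinate by $O(\mu)$. It takes the segments $\{x\}\times[-r',r']$ to sets of diameter $O(\mu)$.

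Multiply the isotopy by the identity in the third coordinate, and cut it off outside $[-r_1,r_1]$. This gives a diffeomorphism $\theta_1$. The boundary of our curve now lies in the image under $h_1=\chi_1h\theta_1$ of the open box with sides $(a_1,b_1)$, $(-r',r')$, $(-r_1,r_1)$. The segments in the second coordinate direction have images of diameter less than $\varepsilon/2$, if $\mu$ and $\|\chi_1\|$ are small.

Repeat the construction for $h_1$, using the first and third coordinates and a much smaller mesh. The resulting map $h'=\chi_2\chi_1h\theta_1\theta_2$ has all the stated properties. $\square$

**3. Separating two curves by a nearby sphere.**

**Lemma 5.** *Let $\Sigma\subset\partial\mathbb B$ be a smooth sphere, and let $N\cong\Sigma\times(-1,1)$ be a tubular neighbourhood whose fibres have diameter less than $\varepsilon$. Let $V^\pm$ be curves whose boundaries lie in the interiors of two disjoint smooth closed balls in $N$. Then there are curves $V_1^\pm$ close to $V^\pm$ and a diffeomorphism $\psi$ with $\|\psi\|<3\varepsilon$ such that $\psi(\partial V_1^\pm)\subset U^\pm(\Sigma)$.*

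**Proof.** For disjoint smooth arcs $\alpha^\pm\subset N$ and a number $e>0$, consider the following property.

$(*)$ *For all neighbourhoods $T^\pm$ of $\alpha^\pm$ there are curves $V_1^\pm$ close to $V^\pm$ and a diffeomorphism $\psi$ with $\|\psi\|<e$ such that $\psi(\partial V_1^\pm)\subset T^\pm$.*

Lemma 4 places the boundaries in two disjoint tubes in $N$ of width less than $\varepsilon/2$. The tubes may be treated as fixed: use $\chi^{-1}$ to return from $\chi h\theta(Q')$ to $h\theta(Q')$, and note that the corridors in the proof of Lemma 4 can be prescribed independently of how closely we approximate. Contracting the cross-sections moves any compact subset of a tube into any given neighbourhood of its core arc. Thus $(*)$ holds with $e=\varepsilon$ for some pair of arcs. In what follows we may also fix the required accuracy of approximation once and for all, and divide it among the finitely many steps.

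Let $\pi:N\to\Sigma$ be the projection. At an arbitrarily small cost in $e$, we arrange that $\pi$ immerses $\alpha^+\cup\alpha^-$ with finitely many transversal double points, none of them at an endpoint. We claim that one crossing can be removed at an arbitrarily small cost in $e$.

Start at an endpoint of an arc that has crossings, and follow this arc to its first crossing. Call the traversed part $\gamma$, and let $\alpha$ be the other strand at this crossing. Choose an arc $c\subset N$ that starts on $\alpha$ at the crossing, runs directly above or below $\gamma$, and ends a little beyond the endpoint of $\gamma$. Since $\pi(\gamma)$ has no other crossings, $c$ meets $\alpha^+\cup\alpha^-$ only at its initial point.

Take tubular neighbourhoods $T^\pm$ of small thickness $d$. Add to the one containing $\alpha$ a tube of thickness $d$ around $c$, and call the result $T$. Let $\Pi$ be a vertical strip along $c$ that cuts across the tube around $\alpha$, splits the added tube lengthwise, and ends just before its tip. Then $\Pi\cap T$ is connected and contains a part of $\partial\Pi$. The set $T\setminus\Pi$ is a bent tube of width $O(d)$. Its core leaves $\alpha$ just before the crossing, follows one side of $c$, turns around the end of $c$, and returns along the other side.

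In projection this core goes around the endpoint of $\gamma$ instead of crossing $\gamma$. For small $d$ no new crossing appears. Apply Lemma 3 to $\psi^{-1}(T)$ and $\psi^{-1}(\Pi)$; the other curve is not affected. Then contract the cross-sections of the bent tube. We get $(*)$ for the new pair of arcs, with $e$ increased by $O(d)$. This proves the claim.

After finitely many steps we have $(*)$ with $e<2\varepsilon$ and with $\pi(\alpha^+)\cap\pi(\alpha^-)=\emptyset$. A diffeomorphism preserving the fibres of $N$ now moves $\alpha^+$ into $U^+(\Sigma)$ and $\alpha^-$ into $U^-(\Sigma)$. Composing it with $\psi$ finishes the proof. $\square$

**4. Two sharply bent discs.** For $m\ge1$ let $\mathcal D_m$ be the family of holomorphic maps $\phi:\Delta\to\mathbb B$ with
$$\max_{1\le j\le m}|\phi^{(j)}(0)|\ge1/m.$$

**Lemma 6.** *Let $\Sigma$ be generic, $N$ a tubular neighbourhood of $\Sigma$, $O$ an open ball meeting $\widehat\Sigma$, and $m\ge1$. Then there are an open ball $O'\subset O$ and curves $V^\pm$ such that:*

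- *both curves meet $O'\cap\mathbb B$;*
- *their boundaries lie in the interiors of two disjoint smooth closed balls in $N$;*
- *every curve close enough to $V^+$ meets $\phi(\Delta)$ for all $\phi\in\mathcal D_m$ with $\phi(0)\in O'$.*

**Proof.** Take a regular leaf that meets $O$. Approximate its parametrization in $C^1(\overline\Delta)$ by a polynomial map, and dilate by a factor slightly greater than 1. We obtain a holomorphic embedding $P$ of $\overline\Delta$ with $P(\partial\Delta)\cap\overline{\mathbb B}=\emptyset$. It meets $\partial\mathbb B$ transversally along one circle $\gamma$, which is $C^1$-close to the boundary of the leaf. So $\gamma$ bounds an embedded disc in $N$. Choose $a\in\Delta$ with $q=P(a)\in O\cap\mathbb B$.

Take a holomorphic vector field $\nu$ along $P$ with $\det(P',\nu)=1$. Then $(\zeta,\omega)\mapsto P(\zeta)+\omega\nu(\zeta)$ defines coordinates near $P(\overline\Delta)$. For $0<\kappa\ll1$ and $|t|\ll\kappa$ let
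$$V_t=\{\omega^{m+1}=\kappa(\zeta-a)+t\}\cap\overline{\mathbb B}.$$
These are curves in our sense, since the second Cousin problem is solvable in a ball.

The discs $\omega=\text{const}$ are disjoint, so the framing of $\gamma$ given by $\omega$ has linking number zero. The knot $\partial V_0$ runs $m+1$ times along $\gamma$ and once around it. It therefore bounds an embedded disc in $N$, formed by $m+1$ parallel copies of the disc bounded by $\gamma$, joined by twisted bands. For small $t\ne0$ the knot $\partial V_t$ is a push-off of $\partial V_0$. Their linking number is zero, since $V_t\cap V_0=\emptyset$. So $\partial V_t$ bounds a parallel disjoint disc in $N$. Thickening the two discs gives the two balls.

Put $V^+=V_0$. Suppose that $\phi:\Delta\to V^+$ is holomorphic and $\phi(0)=q$. Its $\omega$-coordinate is $O(\kappa^{1/(m+1)})$, and its $\zeta$-coordinate differs from $a$ by a function vanishing to order at least $m+1$. By Cauchy's inequalities, $\phi\notin\mathcal D_m$ once $\kappa$ is small. Fix such a $\kappa$, and let $F$ define $V^+$ in $\mathbb B$.

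If the last assertion of the lemma failed for every ball $O'$ centred at $q$, there would be functions $F_n\to F$ and maps $\phi_n\in\mathcal D_m$, with $\phi_n(0)\to q$ and $F_n\circ\phi_n$ free of zeros. A subsequence of $\phi_n$ converges to some $\phi\in\mathcal D_m$ with $\phi(0)=q$. Hurwitz's theorem gives $F\circ\phi\equiv0$, which we have just excluded. So a suitable $O'$ exists.

Finally put $V^-=V_t$, with $t\neq0$ so small that $P(a-t/\kappa)\in O'\cap\mathbb B$. $\square$

**5. The category argument.** For $h\in\mathcal H$ write $Y_h$ for the hull of $h(S_0)$. By Lemma 1(c), applied with $q^\pm\in U^\pm$ and $S'=S$, the set $Y_h$ meets the segment $[q^+,q^-]$. Hence $Y_h\cap\mathbb B\neq\emptyset$. Put
$$Z_m(h)=\{\phi(0):\ \phi\in\mathcal D_m,\ \phi(\Delta)\subset Y_h\}.$$
Every point of an analytic disc in $Y_h$ belongs to some $Z_m(h)$.

For an open ball $O\subset\mathbb C^2$ let $\frac12O$ be the concentric closed ball of half the radius. Let $\mathcal U(O,m)$ be the interior of the set of those $h$ for which one of the following holds:

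(i) $Y_h\cap\frac12O=\emptyset$;

(ii) some open ball $O'\subset O$ meets $Y_h$ and misses $Z_m(h)$.

We show that $\mathcal U(O,m)$ is dense in $\mathcal H$. It suffices to approximate a diffeomorphism $h$ for which $\Sigma=h(S_0)$ is generic. If $\widehat\Sigma$ misses $O$, then (i) holds near $h$ by semicontinuity.

Otherwise apply Lemma 6 with a very thin $N$, and then Lemma 5. We obtain curves $V_1^\pm$, both meeting $O'\cap\mathbb B$, such that $V_1^+$ meets $\phi(\Delta)$ whenever $\phi\in\mathcal D_m$ and $\phi(0)\in O'$. We also obtain a diffeomorphism $h_1=\psi^{-1}\circ h$, as close to $h$ as we wish, such that
$$\partial V_1^\pm\subset U^\pm(\Sigma_1),\qquad\Sigma_1=h_1(S_0).$$
After a further small perturbation, $\Sigma_1$ is generic. Apply Lemma 1(b) to the normalized components of $V_1^\pm$ in a closed ball of radius slightly less than 1. It gives $V_1^\pm\subset G^\pm(\Sigma_1)$.

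Now let $h'\in\mathcal H$ be close enough to $h_1$. By semicontinuity, $Y_{h'}$ misses $V_1^+$. Hence $Z_m(h')$ misses $O'$. By Lemma 1(c), $Y_{h'}$ meets a segment joining a point of $V_1^+\cap O'$ to a point of $V_1^-\cap O'$. So (ii) holds for all such $h'$, and $h_1\in\mathcal U(O,m)$.

Let $h$ belong to $\mathcal U(O,m)$ for all $m$ and for all balls $O$ with rational centre and radius. These $h$ form a residual set. Every neighbourhood of a point of $Y_h$ contains such a ball $O$ with this point in $\frac12O$, and then (ii) must hold. Thus each $Z_m(h)$ is nowhere dense in $Y_h$, and so also in its open subset $Y_h\cap\mathbb B$. This proves the third part. $\square$

## 5. Proof of the fourth part of the theorem

Let $V$ be a curve that meets $\mathbb B$. After a small perturbation $\partial V$ is a smooth link, so $\partial V\subset h_0(\operatorname{int}Q_0)$ for some diffeomorphism $h_0$ and some box $Q_0$. Apply Lemma 4 repeatedly, with numbers $\varepsilon_n$ that decrease rapidly. We obtain curves $V_n$, nested boxes $Q_n$ with half-sides $r_n$, and diffeomorphisms $h_{n+1}=\chi_nh_n\theta_n$, such that
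$$\partial V_n\subset h_n(Q_n).$$
We can arrange that $\bigcap Q_n$ is a nondegenerate segment $I$. We can also arrange that defining functions $F_n$ of $V_n$ converge locally uniformly in $\mathbb B$ to a function $F$, which is as close as we wish, on a given compact set, to a defining function of $V$.

The distance from $h_{n+1}$ to $h_n$ is at most the width of $h_n$ on $Q_n$, plus a term that tends to zero with $\varepsilon_n$. The distance between their inverses is $O(r_n)$, plus a term of the same kind. For a suitable choice of $\varepsilon_n$, the maps $h_n$ therefore converge in $\mathcal H$ to a homeomorphism $h$.

All changes after step $n$ take place inside $Q_n$ and its image. Hence $h(Q_n)=h_n(Q_n)$, and these sets decrease to the tame arc $\Gamma=h(I)$.

For $k\ge n$ the maximum principle puts $V_k$ in the hull of $h(Q_n)$. By Hurwitz's theorem, the analytic curve $\{F=0\}$ lies in all these hulls, and therefore in $\widehat\Gamma$. It is nonempty if the approximation is good enough. Its boundary lies in $\widehat\Gamma\cap\partial\mathbb B=\Gamma$. This proves the fourth part. $\square$

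**Remark.** The proof of part 1 uses the unitary symmetries of the ball, and we do not claim it for general strictly pseudoconvex domains. Nor does it show that the hull of a $C^1$ sphere is a manifold. In part 3 we do not exclude every analytic disc from the hull; we do not know whether this can be achieved for a sphere in $\partial\mathbb B$.
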